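\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2.8cm,bottom=2.8cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spn}{span}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Prescribing Liouville theorems on coverings]{Prescribing the Liouville theorem for ancient caloric functions on Riemannian coverings}
\author{Claude}
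\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the Liouville theorem for bounded ancient solutions of the heat equation on a regular covering of a closed manifold depends on the metric of the base. For a surface of genus at least two, a subset of moduli space is the exact set of validity of the theorem on some covering if and only if it is a $G_\delta$. Moreover, the coverings on which the theorem holds determine the point of Teichm\"uller space. We prove similar realization results in higher dimensions and for random walks on groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $M\to N$ be a regular covering of a closed manifold, and lift to $M$ a Riemannian metric $g$ of $N$. Lyons and Sullivan \cite{LS} proved the following two facts.
\begin{enumerate}
\item If the deck group is nilpotent, every bounded harmonic function on $M$ is constant.
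\item If the deck group is not amenable, $M$ has non-constant bounded harmonic functions.
\end{enumerate}
Neither statement involves $g$. In this paper we fix the covering and ask what the set of metrics for which the Liouville theorem holds can look like.

The heat equation leads to the same question. By an {\em ancient caloric function} we mean a nonnegative solution of $\partial_t u=\Delta u$ on $M\times\,]-\infty,0[$. Following the work of Souplet--Zhang \cite{SZ} and Lin--Zhang \cite{LZ}, the optimal growth conditions for such functions were found in \cite{Mo}.

\begin{theorem}[Mosconi]\label{Moth}
Let $u$ be an ancient caloric function on a complete manifold $M$, and let $x_0\in M$.
\begin{enumerate}
\item If ${\rm Ric}\ge0$ and $u(x,t_0)\le e^{o({\rm d}(x,x_0))}$ for one $t_0$, then $u$ is constant.
\item If ${\rm Ric}$ is bounded from below and $u(x,t)\le e^{o({\rm d}(x,x_0)-t)}$, then $u$ does not depend on $t$.
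\end{enumerate}
\end{theorem}

When negative curvature is allowed, a growth condition therefore only removes the time variable. Whether even boundedness forces constancy is left to the geometry. We call $(M,g)$ {\em Liouville} if all its bounded ancient caloric functions are constant. For a covering of a closed manifold, Theorem \ref{Moth} shows that this amounts to the constancy of bounded harmonic functions.

T.~Lyons \cite{L} showed that the latter property can be lost when a metric is replaced by a uniformly equivalent one; see also \cite{B}. Those examples have no cocompact group of isometries. For regular coverings, the classical criteria \cite{LS,K,E} involve only the deck group (see \cite{BP} for an account), and it has been asked whether the metric matters at all \cite{Po}. The discrete form of this question is the stability problem for symmetric finitely supported random walks on a group, discussed in \cite{EF,Go}. Erschler and Frisch \cite{EF} proved stability for linear groups in positive characteristic. Without moment conditions, the Liouville property is known to depend on the measure \cite{KV,FHTV,FF}.

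Our main result is the following.

\begin{theorem}\label{main}
Let $N$ be a closed oriented surface of genus at least two, let $\mathcal M$ be its moduli space, and let $[g]\in\mathcal M$ be the class of a metric $g$.
\begin{enumerate}
\item A set $\mathcal A\subseteq\mathcal M$ is a $G_\delta$ if and only if there is a regular covering $M\to N$ such that, for every metric $g$ on $N$,
\[
(M,g)\ \text{is Liouville}\quad\Longleftrightarrow\quad [g]\in\mathcal A.
\]
\item Let $g_1,g_2$ be metrics on $N$. Every regular covering which is Liouville for $g_1$ is Liouville for $g_2$ if and only if there is a conformal diffeomorphism $(N,g_1)\to(N,g_2)$ homotopic to the identity.
\end{enumerate}
\end{theorem}

By the first statement, there is a covering which is Liouville for exactly one point of $\mathcal M$, and another which is Liouville for all points but one. A third has non-constant bounded harmonic functions precisely when the algebraic curve $(N,[g])$ can be defined over a number field, so that both behaviours are dense. The second statement is a rigidity theorem: the only comparison principle valid on all coverings is conformal invariance.

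The quantity which governs our coverings makes sense in any dimension. Fix $b\ge2$ and let $\mathcal P$ be the set of positive definite quadratic forms on the dual of $\R^b$. By a {\em cone} we mean any subset of $\mathcal P$ invariant under positive scalars. Given an epimorphism $\psi:\pi_1(N)\to\Z^b$, a metric $g$ defines a form $q_g\in\mathcal P$: the value $q_g(\chi)$ is the squared $L^2$ norm of the harmonic $1$-form representing $\chi\circ\psi\in H^1(N,\R)$.

\begin{theorem}\label{manth}
Let $N$ be a closed manifold and $\psi:\pi_1(N)\to\Z^b$ an epimorphism. Suppose that $\psi$ factors through an epimorphism onto a free group, or that $N$ is an orientable surface of genus at least two. For every $G_\delta$ cone $\mathcal A\subseteq\mathcal P$ there is a regular covering of $N$ which is Liouville exactly for the metrics with $q_g\in\mathcal A$.
\end{theorem}

Both theorems come from a statement on groups. A probability measure $\mu$ on a finitely generated group $\Gamma$ is {\em admissible} if it is symmetric, has finite third moment, and its support generates $\Gamma$. The pair $(\Gamma,\mu)$ is {\em Liouville} if every bounded function with $u(\gamma)=\sum_\alpha u(\gamma\alpha)\mu(\alpha)$ for all $\gamma$ is constant. An epimorphism $\psi:\Gamma\to\Z^b$ defines the covariance $q_\mu(\chi)=\sum_\gamma\chi(\psi(\gamma))^2\mu(\gamma)$.

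\begin{theorem}\label{grth}
For every $G_\delta$ cone $\mathcal A\subseteq\mathcal P$ there are a finitely generated group $\Gamma$ and an epimorphism $\Gamma\to\Z^b$ such that, for every admissible $\mu$, the pair $(\Gamma,\mu)$ is Liouville if and only if $q_\mu\in\mathcal A$.
\end{theorem}

In particular the metric and the measure do matter. The content of the theorems is that the dependence can be prescribed at will, for all metrics or measures at once.

We briefly describe the method. The walk on $\Gamma$ adds random multiples of a moving vector in a vector space over $\F_2$. It is Liouville when the positions of this vector span a space of sublinear dimension. This kind of entropy count goes back to the lamplighter groups of \cite{KV} and was developed in \cite{E,EF}. For lamplighters the alternative is that between recurrence and transience, which does not depend on the measure. Our new ingredient is Lemma \ref{test}, a family of finite linear groups in which the dimension of the span performs an arbitrary statistical test on the frequencies of the generators. Infinitely many tests are then placed far apart on a recurrent graph, in the manner of the permutational and diagonal products of \cite{BE,BZ}. The idea of telling two walks apart by the law of large numbers is already present in \cite{L,B}.

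\section{Proof of the main result}

All manifolds are connected. We use the same letter for a measure on a group and for its image in a quotient. Spans and dimensions are over $\F_2$ unless otherwise stated. We need two classical results, taken from \cite{D,KV} and \cite[Theorem 12.1]{Mi} respectively.

\begin{proposition}[Entropy criterion]\label{entropy}
Let $Y_n$ be the random walk of an admissible measure $\mu$ on $\Gamma$. The Shannon entropy of $Y_n$, divided by $n$, has a limit $h(\Gamma,\mu)$, which is also the almost sure limit of $-\frac1n\log\mu^{*n}(Y_n)$. It vanishes if and only if $(\Gamma,\mu)$ is Liouville.
\end{proposition}

\begin{proposition}[Torelli theorem]\label{torelli}
Let $g_1,g_2$ be metrics on a closed oriented surface $N$ of genus at least two, whose $L^2$ norms on $H^1(N,\R)$ are proportional. Then there is a biholomorphism $(N,g_1)\to(N,g_2)$ acting as $\pm1$ on $H^1(N,\R)$.
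\end{proposition}

The usual hypothesis is that the two Hodge stars agree on $H^1$. Here they are positively proportional and both have square $-1$, so they do agree.

\smallskip

We now set up the construction. Let
\[
\Pi=\Z^b*\langle\tau\rangle*\langle f\rangle*\langle\sigma\rangle
\]
be the free product of $\Z^b$ with three infinite cyclic groups. Let $|\gamma|$ be the word length for the generators $\tau,f,\sigma$ and the standard basis of $\Z^b$. We project $\Pi$ onto $\Z^b$ by killing $\tau,f,\sigma$, and so regard linear forms on $\R^b$ as homomorphisms on $\Pi$. Let $\chi_1,\dots,\chi_p$ be the coordinates together with the sums of two distinct coordinates. A quadratic form is determined by its values on them. Put $r=p+5$ and $\chi_i=\chi_1$ for $p<i\le r$.

The group $\Pi$ acts on the right on the union of $r$ lines $X=\{1,\dots,r\}\times\Z$. An element $\gamma\in\Z^b$ sends $(i,d)$ to $(i,d+\chi_i(\gamma))$. The generator $\tau$ permutes the points $(i,0)$ cyclically and fixes the others, while $f$ and $\sigma$ act trivially. We give $X$ the distance of its Schreier graph, and write $o=(1,0)$ and $|(i,d)|=|d|$.

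A {\em labelling} with values in a group $H$ is a map $\Phi:X\to H$, trivial at $(i,d)$ for $d\le0$, such that the labels on each single line commute and have square $1$. It defines a cocycle by
\[
\beta(x,\gamma\gamma')=\beta(x,\gamma)\,\beta(x\gamma,\gamma'),\qquad \beta(x,f)=\Phi(x),
\]
with $\beta(x,\cdot)=1$ on the other generators. Let $V$ be an $\F_2H$-module and $0\ne m\in V$. Then $\Pi$ acts linearly on the finitely supported maps $w:X\to V$ by
\[
(\gamma\cdot w)(x)=\beta(x,\gamma)\,w(x\gamma).
\]
Let $\Lambda$ be the resulting linear group. Let $w_0$ be the map equal to $m$ at $o$ and to $0$ elsewhere, and set
\begin{equation}\label{Gamma}
\V=\spn(\Lambda w_0),\qquad \Gamma=\V\rtimes\Lambda.
\end{equation}
The group $\Gamma$ is a quotient of $\Pi$: send $\sigma$ to $w_0$ and the other generators to their images in $\Lambda$. The projection $\Pi\to\Z^b$ factors through $\Gamma$, since it can be read from the action on $X$.

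Let $\K_k$ be the set of symmetric probability measures on $\Pi$ such that
\[
\sum_\gamma|\gamma|^3\mu(\gamma)\le k,\qquad \mu(\gamma)\ge1/k\quad\text{for }|\gamma|\le1.
\]
For $\mu\in\K_k$ and $\eps=1/(2k)$ we write
\[
\mu=\eps\,\frac{\delta_1+\delta_f}2+\eps\,\frac{\delta_1+\delta_\sigma}2+(1-2\eps)\,\mu',
\]
where $\mu'$ still charges the generators and their inverses. Accordingly, each step of the random walk $Y_n$ is an {\em $f$-coin}, a {\em $\sigma$-coin} or an {\em ordinary step}. The {\em particle} $oY_n$ is a symmetric Markov chain on $X$, whose motion does not depend on the outcomes of the coins. Its Dirichlet form is
\[
\E(\phi)=\frac12\sum_{x,\gamma}\mu(\gamma)\,\big(\phi(x\gamma)-\phi(x)\big)^2.
\]
It is recurrent, because $(1-|x|/d)^+$ has energy $O(1/d)$. The returns to $o$ cut the walk into independent, identically distributed {\em excursions}. Let $h_j$ be the value of $\beta(o,Y_n)$ at the end of the $j$-th excursion, with $h_0=1$. This is a random walk on $H$.

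\begin{lemma}\label{criterion}
Suppose that, for arbitrarily large $d$, the labels of the points with $|x|<d$ generate a group of order at most $d^3$. Let $\mu\in\K_k$.
\begin{enumerate}
\item If $\liminf_{T\to\infty}T^{-1}\,\EE\dim\spn\{h_jm:j\le T\}=0$, then $(\Gamma,\mu)$ is Liouville.
\item If $\PP\big(m\notin\spn\{h_jm:j\ge T\}\big)>0$ for some $T$, then $(\Gamma,\mu)$ is not Liouville.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $(\Lambda,\mu)$ is Liouville. Take $d$ as in the hypothesis and $R=\lfloor d/3\rfloor$. Consider the words $\gamma$ all of whose prefixes satisfy $|\chi_i|\le R$ for every $i$. The image of $\gamma$ in $\Lambda$ is determined by the map $x\mapsto(x\gamma,\beta(x,\gamma))$.

A point of the $i$-th line with $|x|>R$ never reaches $(i,0)$ while $\gamma$ is read. The labels of that line are commuting involutions. Hence, on all these points, the map is determined by $\chi_i(\gamma)$ and by $2R+1$ parities, namely those of the numbers of letters $f^{\pm1}$ read at each value of $\chi_i$. Each of the remaining $r(2R+1)$ points stays in $\{|x|\le2R\}$, so it has at most $r(4R+1)d^3$ possible images. Our words therefore have at most $e^{CR\log R}$ images in $\Lambda$.

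By the inequalities of Kolmogorov and Chebyshev, $Y_n$ is represented by such a word with probability at least $1-Cn/R^2$. Choosing $n=\lfloor R^{3/2}\rfloor$ in Proposition \ref{entropy} gives $h(\Lambda,\mu)=0$.

Next put $w_n=Y_n\cdot w_0$. If $n$ is the time of the $j$-th return to $o$, then $w_n$ is supported at $o$, with value $h_jm$. At all other times $w_n(o)=0$. Call $n$ {\em marked} if step $n+1$ is a $\sigma$-coin, and set
\[
\V_n=\spn\{w_l:l<n\text{ marked}\},\qquad \alpha=\PP(w_0\notin\V_\infty).
\]
Condition on everything except the outcomes of the $\sigma$-coins. The image of $Y_n$ in $\Gamma$ then has a fixed linear part, and its translation part is uniform on a coset of $\V_n$.

Call a marked time $n$ {\em essential} if $w_n$ is not in the span of the vectors at later marked times. The vectors at essential times are linearly independent. By the strong Markov property, every finite stopping time is essential with probability $\eps\alpha$. Consequently
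\begin{equation}\label{alpha}
h(\Gamma,\mu)\ge\eps\alpha\log2,\qquad \EE\dim\spn\{h_jm:j\le T\}\ge\eps\alpha T.
\end{equation}

Suppose that $\alpha=0$, and let $\lambda\in\Lambda$. With positive probability the walk begins with a fixed sequence of ordinary steps whose product has linear part $\lambda^{-1}$. The Markov property then gives $\lambda w_0\in\V_\infty$ almost surely. Thus $\V_\infty=\V$ almost surely. For a bounded harmonic function $u$, $\gamma\in\Gamma$ and $w\in\V$ we get
\[
|u(\gamma w)-u(\gamma)|=\big|\EE\big(u(\gamma wY_n)-u(\gamma Y_n)\big)\big|\le2\,\|u\|_\infty\,\PP(w\notin\V_n)\to0.
\]
So $u$ descends to $\Lambda$ and is constant. Together with \eqref{alpha} this proves (1).

Still assuming $\alpha=0$, the vectors $w_n$ from the $T$-th return onwards also span $\V$ almost surely. Evaluating at $o$ gives $m\in\spn\{h_jm:j\ge T\}$. The hypothesis of (2) therefore forces $\alpha>0$, and \eqref{alpha} concludes the proof.
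\end{proof}

An excursion {\em visits} $z\in X$ if the particle is at $z$ after one of its steps. Fix a shortest word for each element of $\Pi$. The excursion {\em meets} $z$ if the particle passes through $z$ when the steps are spelled out. Only the labels of points which are met can contribute to the cocycle. An excursion which meets $(i,d')$ also meets $(i,d)$ for $1\le d\le d'$.

\begin{lemma}\label{excursions}
Let $\mu\in\K_k$ and $z=(i,d)$ with $d\ge1$. An excursion
\begin{enumerate}
\item visits $z$ with a probability which equals $q_\mu(\chi_i)/(2d)+O(d^{-2})$ and is at least $c/d$;
\item meets $z$ without visiting it with probability $O(d^{-2})$;
\item visits $z$, but tosses no $f$-coin at one of the points $(i,d+1),\dots,(i,d+l)$, with probability $O(d^{-2})$;
\item visits both $z$ and a given $z'=(i',d')$, where $i'\ne i$ and $d'\ge d$, with probability $O(d^{-3/2})$.
\end{enumerate}
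The constants depend only on $b$ and $k$, and in (3) also on $l$.
\end{lemma}

\begin{proof}
Let $\pi$ be the probability of visiting $z$, and let $v(x)$ be the probability of reaching $z$ before $o$ when starting from $x$. By recurrence (see \cite[Chapters 2 and 9]{LP}),
\begin{equation}\label{green}
\E(v,\zeta)=\pi\,\big(\zeta(z)-\zeta(o)\big)\qquad\text{whenever }\E(\zeta)<\infty.
\end{equation}
The same identity holds with two neighbours $x,y$ in place of $o,z$, and the constant replacing $\pi$ is then at least $1/k$. Testing each identity with the potential of the other gives $|v(x)-v(y)|\le k\pi$. In particular $\pi\ge c/d$.

Let $\phi(i,j)=\min\{j^+,d\}/d$, and let $\phi=0$ on the other lines. This function is $1/d$-Lipschitz. Let $\rho$ be the distance from $\{o,z\}$. If $\rho(x)>|\gamma|+r$, then $\phi(x\gamma)-\phi(x)$ equals $\chi_i(\gamma)/d$ when $x=(i,j)$ with $0<j<d$, and vanishes otherwise. Let $\mathcal L$ be the generator of the chain. The third moment bound and the symmetry of $\mu$ give
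\[
\E(\phi)=\frac{q_\mu(\chi_i)}{2d}+O(d^{-2}),\qquad |\mathcal L\phi(x)|\le\frac1d\sum_{|\gamma|+r\ge\rho(x)}|\gamma|\,\mu(\gamma).
\]
By \eqref{green} we have $\E(v)=\pi$ and $\E(v,\phi-v)=0$, so that $\pi\le\E(\phi)\le C/d$. Hence $v$ is $C/d$-Lipschitz and $|\phi-v|\le C\rho/d$. It follows that
\begin{equation}\label{close}
\E(\phi)-\pi=\E(\phi-v)=-\sum_x(\phi-v)(x)\,\mathcal L\phi(x)=O(d^{-2}),
\end{equation}
which proves (1).

By reversal of paths, the expected number of steps of the excursion which start at $x$ before any visit to $z$ is $1-v(x)$. If a step $\gamma$ from $x$ passes through $z$, then both $x$ and $x\gamma$ are within distance $|\gamma|$ of $z$. So the probability in (2) is at most
\[
\sum_{x,\gamma}\mu(\gamma)\,(1-v(x))\,(1-v(x\gamma))\le C\sum_\gamma\mu(\gamma)\,|\gamma|\,(|\gamma|/d)^2,
\]
where the first sum runs over such pairs.

For (3), consider the successive loops of the particle at $z$. Each contains $o$ with probability $\pi$. With probability at least $c(k,l)>0$, a loop goes straight to $(i,d+l)$ and back, tossing the required coins. A loop of the first kind comes first with probability $O(\pi)$, and (3) follows.

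Finally, let $v',\phi'$ correspond to $z'$. By \eqref{green}, the probability in (4) is at most $2\,\E(v,v')$. A term of $\E(\phi,\phi')$ vanishes unless $x$ and $x\gamma$ lie on different lines, so $\E(\phi,\phi')=O(d^{-2})$. We conclude by \eqref{close} and the Cauchy--Schwarz inequality.
\end{proof}

Distant labels will thus act like the following process. Let $G$ be a finite group, let $G_1,\dots,G_r$ be elementary abelian $2$-subgroups, and let $a_1,\dots,a_r>0$. Given $s\in\,]0,\infty[^r$, run independent Poisson processes with rates $a_is_i$. Attach to each point of the $i$-th process an independent uniform element of $G_i$, called a {\em letter of type $i$}. Let $\xi_t$ be the product, from left to right, of the letters up to time $t$. We write
\[
\bar s=\frac{(s_1,\dots,s_p)}{s_1+\dots+s_p}.
\]

\begin{lemma}\label{test}
Let $\Sigma^+,\Sigma^-\subseteq\,]0,\infty[^r$ be compact sets with disjoint images under $s\mapsto\bar s$. Let $\delta>0$, let $K\ge2$ be an integer, and put $I_j=\,](j-1)/K,j/K]$ for $1\le j\le K$. For arbitrarily large integers $n$ there are $G,G_i,a_i$ as above, a finite $\F_2G$-module $E$ and $0\ne e\in E$ with the following properties.
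\begin{enumerate}
\item If $s\in\Sigma^-$, then $\PP\big(\dim\spn\{\xi_te:t\le1\}>100\,n\big)\le\delta$.
\item Let $s\in\Sigma^+$, and let $I\subseteq[n^{-2},1]$ be a random set with at most $n$ points in each $I_j$. Suppose that, given $I$ and the Poisson processes, the letters are independent and uniform. Then $\PP\big(e\in\spn\{\xi_te:t\in I\}\big)\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use three large integers $\ell$, $L$, $\nu$, chosen in this order. The constants $c,c_0,C$ depend only on $\Sigma^\pm$.

Fix a neighbourhood of $\{\bar s:s\in\Sigma^+\}$ whose closure misses $\{\bar s:s\in\Sigma^-\}$. A string in $\{1,\dots,p\}^\ell$ is {\em accepted} if its vector of frequencies lies in this neighbourhood. By Hoeffding's inequality, a string of independent symbols with law $\bar s$ is accepted with probability at least $1-Ce^{-c\ell}$ if $s\in\Sigma^+$, and at most $Ce^{-c\ell}$ if $s\in\Sigma^-$.

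\medskip

{\em The group}. Let $\tilde Q$ be the free product of copies $Q_1,\dots,Q_{p+1}$ of $\F_2^L$. Consider the elements whose normal form has exactly $\ell$ syllables from $Q_1,\dots,Q_p$, with indices forming an accepted string. They make up a finite symmetric set. Since $\tilde Q$ is residually finite, it has a finite quotient $Q$ into which the elements with at most $L^2$ syllables inject. Let $W\subseteq Q$ be the image of our set.

Let $R=\lfloor c_0L/(K\ell)\rfloor$, with $c_0$ to be fixed below, and let $\F$ be the field with $2^\nu$ elements. Let $E_0$ be the $\F$-vector space whose basis consists of the pairs
\[
(\omega,y),\qquad \omega\in\{\pm1\}^{Q\sqcup\{*\}},\quad y\in\Z/KR\Z.
\]
Write $D=2^{|Q|+1}$ for the number of sign vectors $\omega$, and put $n=\nu RD/8$. Let $U_l$ be the $\F$-span of the pairs in which $y$ is the class of an integer in $[-l,l]$, and put $U=U_{2R}$.

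For $x\in Q$ we define four permutations of the basis, each changing one coordinate:
\[
Z_x:\ y\mapsto y+\omega_x,\qquad F_x:\ \omega_x\mapsto-\omega_x,
\]
\[
A_x:\ \omega_x\mapsto\omega_x\omega_*,\qquad B_x:\ \omega_*\mapsto\omega_*\omega_x.
\]
The group $Q$ acts by translating the coordinates of $\omega$, so that conjugation by $x'$ replaces the index $x$ with $x'x$. The operator $Z_xF_x$ is an involution, and it commutes with all four operators of any other index. The product $A_xB_xA_x$ exchanges $\omega_x$ and $\omega_*$. Hence, if $Z_*$ denotes $y\mapsto y+\omega_*$,
\begin{equation}\label{swap}
A_x\,B_x\,A_x\,(Z_xF_x)\,(F_xA_x)\,B_x\,A_x=Z_*.
\end{equation}
In characteristic $2$, any family $\mathcal S$ of commuting involutions gives a homomorphism
\begin{equation}\label{gate}
(\F^{\mathcal S},+)\to GL(E_0),\qquad \theta\mapsto\prod_{S\in\mathcal S}\big(1+\theta_S(1+S)\big).
\end{equation}
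The factor of index $S$ equals $1$ for $\theta_S=0$ and equals $S$ for $\theta_S=1$.

Let $G$ be the affine group of $E_0$, acting linearly on $E=\F_2\oplus E_0$ in the usual way. Let $e=(1,0)$, so that $\xi e=(1,\xi(0))$. The letters are as follows.
\begin{itemize}
\item {\em Clocks}: $G_i=Q_i$ and $a_i=L$, for $i\le p$.
\item {\em Separators}: $G_{p+1}=Q_{p+1}$ and $a_{p+1}=L^3$.
\item {\em Reads}: $G_{p+2}=\{1,Z_1F_1\}$, the index being the identity of $Q$, and $a_{p+2}=L$. We ignore the trivial letters of this type.
\item {\em Gates}: $G_{p+3}$ and $G_{p+4}$ are the images of \eqref{gate} for $\mathcal S=\{A_x,F_x:x\in W\}$ and $\mathcal S=\{B_x:x\in W\}$ respectively, and $a_{p+3}=a_{p+4}=L$. We regard each gate as the image of a uniform parameter $\theta$.
\item {\em Translations}: $G_r$ consists of the translations by vectors of $U$, and $a_r=n^3$.
\end{itemize}
Let $\lambda_t$ be the linear part of $\xi_t$, and let $u_{t'}\in U$ be the vector of a translation occurring at time $t'$. Then
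\begin{equation}\label{orbit}
\xi_t(0)=\sum_{t'\le t}\lambda_{t'}u_{t'}.
\end{equation}

Let $x_t\in Q$ be the product of the clocks and separators up to time $t$. Moving these letters to the right, we get $\lambda_t=O_tx_t$, and so $\lambda_tU=O_tU$. Here $O_t$ is the ordered product of the conjugated reads and gates. A read at time $t$ becomes $Z_xF_x$ with $x=x_t$, which we call its {\em site}. A gate at time $t$ involves the indices in $x_tW$, which it is said to {\em touch}.

Call clocks, reads and gates {\em slow}. With probability tending to $1$ as $L\to\infty$, uniformly in $s$, the following holds on $[0,1]$:
\begin{itemize}
\item there are at most $CL$ slow letters, and no clock is trivial;
\item the separators between any two slow letters have a non-trivial product in $Q_{p+1}$.
\end{itemize}
Indeed, two consecutive slow letters have no separator between them with probability $O(L^{-2})$, and a non-empty product of separators is trivial with probability $2^{-L}$. From now on we work on this event.

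If reads or gates occur at times $t<t'$, then $x_t^{-1}x_{t'}$ is the image of a normal form in which non-trivial elements of $Q_{p+1}$ alternate with the clocks between $t$ and $t'$. This has two consequences. Different reads have different sites. Moreover, {\em a gate touches the site of a read if and only if exactly $\ell$ clocks lie between them and their types form an accepted string.}

Given any set of reads, let $\varsigma_t(\omega)$ be the sum of $\omega_x$ over the sites of those which occur up to time $t$. Since the sites are distinct, Kolmogorov's inequality gives, for large $L$,
\begin{equation}\label{kolm}
\#\big\{\omega:\max_{t\le1}|\varsigma_t(\omega)|>R\big\}\le \frac{CL}{R^2}\,D\le\frac DK.
\end{equation}

\medskip

{\em Case $s\in\Sigma^-$}. The site of a read can be touched only if the $\ell$ clocks before it, or the $\ell$ clocks after it, are accepted. The expected number of such reads is at most $CLe^{-c\ell}$. If $\ell$ is large, there are at most $R$ of them with probability at least $1-\delta/2$.

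The remaining reads commute with all the factors of $O_t$. Gates and the operators $F_x$ preserve each $U_l$, while a read maps $U_l$ into $U_{l+1}$. Therefore
\[
\lambda_tU\subseteq\Big(\prod Z_x\Big)\,U_{3R},
\]
the product being over the untouched sites read up to time $t$. By \eqref{kolm}, all these spaces lie in the sum of $U_{4R}$ and one fixed space of $\F$-dimension at most $(D/K)\,KR$. Hence $\sum_t\lambda_tU$ has $\F$-dimension at most $10RD$, that is, $\F_2$-dimension at most $80n$. By \eqref{orbit} this proves (1).

\medskip

{\em Case $s\in\Sigma^+$}. The clocks cut the time axis into gaps, which we group into consecutive {\em chunks} of $2\ell+1$ gaps. A chunk is {\em good} if
\begin{itemize}
\item the slow letters in its first gap are exactly three gates, of types $p+3,p+4,p+3$ in this order, and the same holds in its last gap;
\item the only slow letter in its middle gap is a read;
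\item the two strings of $\ell$ clocks on either side of that read are accepted.
\end{itemize}
The chunks are independent and identically distributed. For large $\ell$, each is good with probability at least $c$. We can therefore fix $c_0$, independently of $\ell$, so that each $I_j$ contains $R$ good chunks with probability tending to $1$ as $L\to\infty$. On this event, select $R$ good chunks in each $I_j$.

We claim that, outside a further event whose probability tends to $0$ as $\nu\to\infty$,
\begin{equation}\label{rank}
\dim_\F\sum_{t\in\mathcal T}\lambda_tU\ge\frac{lRD}4\qquad\text{for every set $\mathcal T$ meeting $l$ of the intervals $I_j$.}
\end{equation}

We first check \eqref{rank} for one special choice of the gate parameters, with values in $\{0,1\}$. In a selected chunk, the six gates of the first and last gaps all touch the site $x$ of the middle read. We choose their parameters so that they become the factors appearing in \eqref{swap}. All other gates are set equal to $1$. The other reads then commute with every factor, and we find
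\[
\lambda_tU=Z_*^{k(t)}\Big(\prod Z_x\Big)\,U.
\]
Here $k(t)$ counts the middle reads of selected chunks up to time $t$, and the product runs over the sites of the other reads up to time $t$. This also holds at times inside a selected chunk, since operators acting only on $\omega$ preserve $U$.

For $t\in I_j$ we have $(j-1)R\le k(t)\le jR$. By \eqref{kolm}, applied to the other reads, at least $D/4$ sign vectors satisfy $\omega_*=1$ and $\max_t|\varsigma_t(\omega)|\le R$. For these $\omega$, the space $\lambda_tU$ contains all $(\omega,y)$ with $(j-1)R<y\le jR$. This gives \eqref{rank} for the special parameters.

Now \eqref{rank} is guaranteed by the non-vanishing of finitely many minors. These are polynomials in the gate parameters with coefficients in $\F_2$, and we have just seen that they can be chosen non-zero. Their number and degrees are bounded independently of $\nu$. A non-zero polynomial vanishes at a uniform point with probability at most its degree divided by $|\F|$. The claim follows.

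For large $\nu$ we may also assume that a translation occurs before time $n^{-2}$. Condition on $I$ and on everything except the vectors of the translations. Delete from $I$ every point such that no translation has occurred since the previous point. This does not change $\{\xi_te:t\in I\}$. Let $t_1<t_2<\dots$ be the remaining points, and let $t_0=0$.

By \eqref{orbit}, the increments $\xi_{t_i}(0)-\xi_{t_{i-1}}(0)$ are independent. The $i$-th one is uniform on a subspace containing $\lambda_{t_i'}U$ for some $t_i'\in\,]t_{i-1},t_i]$. Assign it to the interval $I_j$ containing $t_i'$. Each interval receives at most $n+1$ increments. By \eqref{rank}, a sum of increments assigned to exactly $l$ intervals is uniform on a space of $\F_2$-dimension at least $2ln$. So the increments are linearly dependent with probability at most
\[
\sum_{l\ge1}\binom Kl\,2^{l(n+1)}\,2^{-2ln}=(1+2^{1-n})^K-1,
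\]
which tends to $0$ as $\nu\to\infty$. If they are linearly independent, then so are the vectors $\xi_{t_i}(0)$. In that case $(1,0)$ is not in the span of the vectors $(1,\xi_{t_i}(0))$. This proves (2).
\end{proof}

We now transfer the test to $X$. Let $\mathcal P_1\subseteq\mathcal P$ be the set of forms of trace $1$, and let $\bar q_\mu\in\mathcal P_1$ be the normalization of $q_\mu$.

\begin{corollary}\label{stage}
For every $k$ there is an integer $\kappa_k\ge1$ with the following property. Let $\mathcal C\subseteq\mathcal O\subseteq\mathcal P_1$, with $\mathcal C$ compact and $\mathcal O$ open. Let $d\ge1$ be an integer and $\eta>0$. For arbitrarily large integers $T$ there are a group $H$ of order at most $T^2$, a labelling with values in $H$ which is trivial for $|x|<d$, a finite $\F_2H$-module $V$ and $0\ne m\in V$ such that, for every $\mu\in\K_k$:
\begin{enumerate}
\item if $\bar q_\mu\in\mathcal C$, then $\PP\big(\dim\spn\{h_jm:j\le T\}>\eta T\big)\le2^{-k}$;
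\item if $\bar q_\mu\notin\mathcal O$, then $\PP\big(m\in\spn\{h_jm:\kappa_kd\le j\le T\}\big)\le2^{-k}$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $\mu\in\K_k$, the eigenvalues of $q_\mu$ lie in $[1/k,k]$. Among the forms $q$ with this property, take those with $\bar q\in\mathcal C$ and those with $\bar q\notin\mathcal O$. The vectors $(q(\chi_i))_{i\le r}$ then fill compact sets $\Sigma^-$ and $\Sigma^+$ as in Lemma \ref{test}. Let $\delta=2^{-k}/10$, and let $K\ge2$ be a fourth power with
\[
100\,K^{-1/4}\le\eta,\qquad 8\,K^{-1/2}\le\delta.
\]
Apply Lemma \ref{test} with $n$ large in terms of $k,K,d$. For an integer $J$, which will tend to infinity, put
\[
T=K^{1/4}n\,2^J,\qquad H=\F_2^J\times G,\qquad V=\F_2[\F_2^J]\otimes E,\qquad m=\delta_0\otimes e.
\]
Label the points $(1,d),\dots,(1,d+J-1)$ with the basis of $\F_2^J$. For each $i$, let $d_i=\lceil T/(2a_i)\rceil$ and label a {\em block} $(i,d_i+1),(i,d_i+2),\dots$ with a basis of $G_i$. All other labels are trivial. For large $J$ we have $d_i>d+J$ and $|H|\le T^2$. Let $z_j$ be the component of $h_j$ in $\F_2^J$.

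Call an excursion {\em void} if it meets no point $(i,d_i)$. Say that it has {\em type $i$} if it tosses an $f$-coin at every point of the $i$-th block and meets no $(i',d_{i'})$ with $i'\ne i$. Put $s_i=q_\mu(\chi_i)$. By Lemma \ref{excursions}, type $i$ has probability $a_is_i/T+O(T^{-3/2})$, and an excursion is neither void nor of some type with probability $O(T^{-3/2})$. These bounds are uniform in $J$ and in $\mu\in\K_k$.

We can therefore couple the types of the first $T$ excursions with the Poisson processes so that the following holds outside an event of probability $O(T^{-1/2})$. The $j$-th excursion is either void, and $](j-1)/T,j/T]$ contains no Poisson point, or it has some type $i$, and that interval contains exactly one point, of type $i$. Now condition on everything except the outcomes of the $f$-coins tossed in the blocks. This determines the sequence $z_j$. The $G$-components of the excursions of type $i$ are then uniform in $G_i$, and they are all independent. We use them as letters, and we use fresh letters if the coupling fails. When it succeeds,
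\[
h_jm=\delta_{z_j}\otimes\xi_{j/T}\,e\qquad\text{for }j\le T.
\]
Since $100\,n\,2^J\le\eta T$, statement (1) follows from Lemma \ref{test}.

For (2) we study the zeros of $z_j$, with constants depending only on $b$ and $k$. There are $2^{J-l}$ characters of $\F_2^J$ whose first non-trivial coordinate is the $l$-th. By Lemma \ref{excursions}, an excursion tosses an $f$-coin at $(1,d+l-1)$ with probability at least $c/(ld)$. On that event, each of these characters of $z_1$ has mean zero. Fourier inversion gives
\begin{equation}\label{return}
\PP(z_j=0)\le2^{-J}+\sum_{l\ge1}2^{-l}e^{-cj/(ld)}.
\end{equation}
Moreover $\PP(z_1\ne0)\le C/d$. Put $j_1=\lfloor T/n^2\rfloor$. Considering the last zero up to time $j_1$, we see that $z_j$ vanishes for some $j\in[\kappa d,j_1]$ with probability at most
\[
\PP(z_{j_1}=0)+\frac Cd\sum_{\kappa d\le j<j_1}\PP(z_j=0)\le\PP(z_{j_1}=0)+\frac{CK^{1/4}}n+C\sum_{l\ge1}l\,2^{-l}e^{-c\kappa/l}.
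\]
The last term is at most $\delta$ for some $\kappa=\kappa_k$ which depends only on $b$ and $k$. The other two terms are at most $\delta$ when $n$, and then $J$, are large.

By \eqref{return}, the expected number of zeros in $[0,T/K]$ is at most $K^{-3/4}n+Cd\le2K^{-3/4}n$. By the Markov property, the number of zeros in any interval of length $T/K$ has second moment at most $8K^{-3/2}n^2$. So the probability that one of the $K$ intervals $TI_j$ contains more than $n$ zeros is at most $8K^{-1/2}\le\delta$.

Thus, outside an event of probability $4\delta$, the set
\[
I=\{j/T:\kappa_kd\le j\le T,\ z_j=0\}
\]
meets the requirements of Lemma \ref{test}. On the exceptional event we redefine $I=\emptyset$. If $m$ lies in the span in (2), and neither this event nor a failure of the coupling occurs, then the component along $\delta_0$ gives $e\in\spn\{\xi_te:t\in I\}$. The total probability is at most $6\delta$ for large $J$.
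\end{proof}

To pass to manifolds we discretize the heat equation. The first statement of the next lemma is the discretization of Furstenberg and Lyons--Sullivan, in the symmetric form of \cite{BL}; see also \cite{BP}. We include a short proof by splitting \cite{Nu}, which also yields the covariance.

\begin{lemma}\label{discrete}
Let $(N,g)$ be a closed manifold with universal covering $\tilde N$. There is an admissible measure $\mu$ on $\pi_1(N)$ with the following properties.
\begin{enumerate}
\item For every normal subgroup $\mathcal N$, the covering $\tilde N/\mathcal N$ is Liouville if and only if $(\pi_1(N)/\mathcal N,\mu)$ is Liouville.
\item On $H^1(N,\R)$, the form $\sum_\gamma\chi(\gamma)^2\mu(\gamma)$ is a positive multiple of the squared $L^2$ norm.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P=e^{\Delta}$ on $\tilde N$, with kernel $P(x,y)>0$. Since the geometry is bounded, $P1=1$, the moments $\int P(x,y)\,{\rm d}(x,y)^j\,dy$ are bounded in $x$, and $P$ fixes the harmonic functions of polynomial growth.

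Choose a smooth bump function $\varphi\ge0$ whose translates $\varphi_\gamma=\varphi\circ\gamma^{-1}$ have disjoint supports, and such that $\varphi(x)\varphi(y)\le P(x,y)/2$. Put
\[
\hat u(\gamma)=\int\varphi_\gamma\, u,\qquad Su=Pu-\sum_\gamma\hat u(\gamma)\,\varphi_\gamma,\qquad a=\int\varphi>0.
\]
The operator $S$ has a symmetric, invariant kernel lying between $P/2$ and $P$, and $S1=1-a\sum\varphi_\gamma$. By cocompactness, $\sup S^21<1$. If $u$ has polynomial growth, then
\[
S^n|u|\le(S^n1)^{1/2}(P^nu^2)^{1/2}
\]
decays exponentially in $n$, locally uniformly. So $R=\sum_{n\ge0}S^n$ is defined on such functions, and $aR\sum\varphi_\gamma=1$. It follows that
\[
\mu(\gamma)=\int\varphi\,R\varphi_\gamma
\]
is a symmetric probability measure with full support and finite moments of all orders.

Let $u$ be harmonic with polynomial growth. Iterating $u=Su+\sum\hat u(\gamma)\varphi_\gamma$ gives $u=R\sum\hat u(\gamma)\varphi_\gamma$. Hence $\hat u$ is $\mu$-harmonic and determines $u$.

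Conversely, let $v$ be bounded and $\mu$-harmonic. Then $u=R\sum v(\gamma)\varphi_\gamma$ is bounded, $\hat u=v$ and $Pu=u$. The function $e^{t\Delta}u$ is periodic in $t$, so it extends to a bounded ancient solution. By Theorem \ref{Moth}, applied after adding a constant, $u$ is harmonic. This correspondence is equivariant and preserves constants, which proves (1).

Let $\chi,\chi'\in H^1(N,\R)$ have the same $L^2$ norm. Let $u_\chi,u_{\chi'}$ be primitives on $\tilde N$ of their harmonic forms, chosen orthogonal to $\varphi$. On $N$ we can solve
\[
\Delta\zeta=2\,|du_\chi|^2-2\,|du_{\chi'}|^2.
\]
Then $u=u_\chi^2-u_{\chi'}^2-\zeta$ is harmonic with quadratic growth, and
\[
\hat u(\gamma)=\hat u(1)+a\,\big(\chi(\gamma)^2-\chi'(\gamma)^2\big).
\]
Since $\hat u$ is $\mu$-harmonic, the form in (2) takes the same value at $\chi$ and $\chi'$. This proves (2).
\end{proof}

\begin{corollary}\label{core}
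Let $N'\to N$ be a finite regular covering of a closed manifold, and let $M'\to N'$ be a regular covering. There is a regular covering $M\to N$ which is Liouville for the same metrics of $N$ as $M'$.
\end{corollary}

\begin{proof}
Write $M'=\tilde N/\mathcal N$. The subgroup $\mathcal N$ has finitely many conjugates $\mathcal N_j$ in $\pi_1(N)$, all normal in $\pi_1(N')$. Let $M=\tilde N/\bigcap\mathcal N_j$. Since $M$ covers $M'$, if $M$ is Liouville then so is $M'$.

Conversely, suppose that $M'$ is Liouville. Each $\tilde N/\mathcal N_j$ is isometric to $M'$. So the measure given by Lemma \ref{discrete} for $N'$ has zero asymptotic entropy on each $\pi_1(N')/\mathcal N_j$. By subadditivity of entropy, the same holds on $\pi_1(N')/\bigcap\mathcal N_j$, and $M$ is Liouville.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grth}]
Write $\mathcal A\cap\mathcal P_1$ as a decreasing intersection of open subsets $\mathcal U_j$ of $\mathcal P_1$. Exhaust each $\mathcal U_j$ by compact sets $\mathcal D_l\subseteq{\rm int}\,\mathcal D_{l+1}$, empty for $l\le0$, and consider the pairs
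\[
\mathcal D_l\setminus{\rm int}\,\mathcal D_{l-1}\ \subseteq\ {\rm int}\,\mathcal D_{l+1}\setminus\mathcal D_{l-2},\qquad l\ge1.
\]
A point of $\mathcal U_j$ lies in at least one of these compact sets and in at most three of these open sets. Enumerate the pairs, for all $j$ and $l$, as $\mathcal C_k\subseteq\mathcal O_k$. Then a point of $\mathcal A\cap\mathcal P_1$ lies in $\mathcal C_k$ for infinitely many $k$, while any other point of $\mathcal P_1$ lies in $\mathcal O_k$ for only finitely many $k$.

We apply Corollary \ref{stage} inductively, starting from $d_1=1$. At stage $k$ we use $\mathcal C_k,\mathcal O_k,d_k$ and
\[
\eta_k=\big(k\,\kappa_{k+1}\dim(V_1\otimes\dots\otimes V_{k-1})\big)^{-1}.
\]
We obtain $T_k,H_k,\Phi_k,V_k,m_k$, and set $d_{k+1}=\lfloor T_k/\kappa_{k+1}\rfloor$. We take $T_k$ so large that $d_{k+1}>d_k$ and $|H_1|\cdots|H_k|\le d_{k+1}^3$.

Let $H=\bigoplus H_k$ and $\Phi=(\Phi_k)_k$. Let $V$ be the restricted tensor product of the $V_k$, spanned by the tensors $\bigotimes v_k$ with $v_k=m_k$ for all large $k$, and let $m=\bigotimes m_k$. Define $\Gamma$ by \eqref{Gamma}. The hypothesis of Lemma \ref{criterion} holds for every $d=d_{k+1}$.

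Let $\mu$ be admissible on $\Pi$. Replacing $\mu$ by a convolution power of $(\delta_1+\mu)/2$ changes neither $\bar q_\mu$ nor, by Proposition \ref{entropy}, the Liouville property. So we may assume that $\mu\in\K_k$ for all large $k$.

\medskip

{\em Case $q_\mu\in\mathcal A$}. Take a large $k$ with $\bar q_\mu\in\mathcal C_k$. Let $n_k$ be the number of excursions, among the first $T_k$, which meet some point $(i,d_{k+1})$. By Lemma \ref{excursions}, $\EE\, n_k\le C\kappa_{k+1}$, where $C$ depends on $\mu$ but not on $k$. For $j\le T_k$, the component of $h_j$ in $\bigoplus_{l>k}H_l$ takes at most $n_k+1$ values. Hence, outside an event of probability $2^{-k}$,
\[
\dim\spn\{h_jm:j\le T_k\}\le\dim(V_1\otimes\dots\otimes V_{k-1})\,\eta_kT_k\,(n_k+1).
\]
This dimension never exceeds $T_k+1$, so its expectation is $O(T_k/k)$. By Lemma \ref{criterion}, $(\Gamma,\mu)$ is Liouville.

\medskip

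{\em Case $q_\mu\notin\mathcal A$}. Choose $k_0\ge2$ such that $\mu\in\K_k$ and $\bar q_\mu\notin\mathcal O_k$ for all $k\ge k_0$. With probability at least $1/2$, the following holds for all $k\ge k_0$ at once. There is a linear functional $\omega_k$ on $V_k$ with $\omega_k(m_k)=1$ which annihilates the $k$-th factor of $h_jm$ whenever $\kappa_kd_k\le j\le T_k$. For $k<k_0$, take any $\omega_k$ with $\omega_k(m_k)=1$.

The functional $\bigotimes\omega_k$ is well defined on $V$ and equals $1$ at $m$. Since $\kappa_{k+1}d_{k+1}\le T_k$, it annihilates $h_jm$ for every $j\ge\kappa_{k_0}d_{k_0}$. By Lemma \ref{criterion}, $(\Gamma,\mu)$ is not Liouville.

\medskip

This proves the equivalence for all admissible measures on $\Pi$. An admissible measure on $\Gamma$, after the same replacement by a power, dominates a multiple of the image of the uniform measure on $\{|\gamma|\le1\}$. Lift the remainder to shortest preimages and symmetrize. This exhibits the measure as the image of an admissible measure on $\Pi$, and the theorem follows.
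\end{proof}

\begin{proof}[Proof of Theorem \ref{manth}]
We first find a finite regular covering $N'\to N$ and an epimorphism
\[
\pi_1(N')\to\psi(\pi_1(N'))*\langle\tau\rangle*\langle f\rangle*\langle\sigma\rangle\cong\Pi
\]
whose composition with the projection to the first factor is $\psi$.

Suppose that $\psi$ factors through a free group. Pass to a normal subgroup of that group with finite index and rank at least $b+3$. By Nielsen transformations, it has a basis in which $\psi$ kills the last three elements. Send these to $\tau,f,\sigma$, and send the others to their images under $\psi$.

If $N$ is a surface, take $N'$ of genus at least $b+3$. The integral symplectic group is transitive on primitive vectors. By induction on the $b$ components of $\psi$, there is a symplectic basis of $H_1(N',\Z)$ such that $\psi$ kills its last three pairs. Realize this basis by standard generators of $\pi_1(N')$. Send the last three pairs to $(\tau,1)$, $(f,1)$, $(\sigma,1)$, and send the other generators to their images under $\psi$. The surface relation is respected.

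Regard $\mathcal A$ as a cone of forms for the lattice $\psi(\pi_1(N'))\subseteq\R^b$. Let $\Gamma$ be the quotient of $\Pi$ constructed in the previous proof, and let $M'\to N'$ be the corresponding covering. Given a metric $g$ on $N$, apply Lemma \ref{discrete} to its lift to $N'$. Pulling back to $N'$ multiplies all squared $L^2$ norms by the degree. So the image of $\mu$ in $\Pi$ is admissible, with covariance proportional to $q_g$. Hence $M'$ is Liouville if and only if $q_g\in\mathcal A$, and Corollary \ref{core} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Let $\mathcal A\subseteq\mathcal M$ be a $G_\delta$, and let $\psi$ be the abelianization of $\pi_1(N)$. The form $q_g$ is a continuous function on Teichm\"uller space, and the preimage of $\mathcal M\setminus\mathcal A$ in that space is $\sigma$-compact. So the set
\[
\{c\,q_g:c>0,\ [g]\notin\mathcal A\}
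\]
is $\sigma$-compact, and its complement $\mathcal A'$ in $\mathcal P$ is a $G_\delta$ cone. By Proposition \ref{torelli}, $q_g\in\mathcal A'$ if and only if $[g]\in\mathcal A$. Theorem \ref{manth} now gives the covering.

Conversely, fix a covering $M$, points $x,y\in M$ and $j\ge1$. Consider the metrics on $N$ for which $M$ has a harmonic function with $|u|\le1$ and $u(x)-u(y)\ge1/j$. By interior elliptic estimates, they form a closed set in the $C^\infty$ topology. Letting $j$ vary and $x,y$ run over a countable dense set, we see that the non-Liouville metrics form an $F_\sigma$. Teichm\"uller space is a countable union of compact sets over which metrics can be chosen continuously. So $\mathcal M\setminus\mathcal A$ is $\sigma$-compact, and $\mathcal A$ is a $G_\delta$.

\medskip

(2) A conformal diffeomorphism homotopic to the identity lifts to every covering, and it preserves harmonic functions. This gives one implication.

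For the other, let $N'\to N$ be a finite regular covering. Suppose that the $L^2$ norms of $g_1$ and $g_2$ on $H^1(N',\R)$ were not proportional. Theorem \ref{manth} for $N'$, with $\mathcal A$ a ray, and Corollary \ref{core} would give a regular covering of $N$ which is Liouville for $g_1$ but not for $g_2$. So the norms are proportional. Proposition \ref{torelli} gives a biholomorphism $F':(N',g_1)\to(N',g_2)$ acting as $\pm1$ on cohomology.

For a deck transformation $\alpha$, the automorphism $F'^{-1}\alpha F'\alpha^{-1}$ of $(N',g_1)$ acts trivially on cohomology. It is therefore the identity. So $F'$ descends to a biholomorphism $F:(N,g_1)\to(N,g_2)$ such that, for every $\gamma\in\pi_1(N)$, the elements $F_*\gamma$ and $\gamma$ are conjugate in $\pi_1(N)/\pi_1(N')$.

There are only finitely many biholomorphisms $(N,g_1)\to(N,g_2)$. Letting $N'$ run through a cofinal sequence of coverings, we find a single $F$ for which $F_*\gamma$ and $\gamma$ are conjugate in every finite quotient. Surface groups are conjugacy separable \cite{St}, so $F_*$ preserves every conjugacy class. Such an automorphism is inner \cite{Gr}, and hence $F$ is homotopic to the identity.
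\end{proof}

\begin{remark}
We do not know whether the group in Theorem \ref{grth} can be chosen finitely presented for some cone other than $\emptyset$ and $\mathcal P$. The proof therefore does not decide whether the Liouville theorem on the {\em universal} covering of a closed manifold can depend on the metric.
\end{remark}

\end{document}
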